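\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rb}{\overline{r}}
\newcommand{\rhob}{\overline{\rho}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
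\newtheorem{prop}[thm]{Proposition}

\title{On the Logarithmic Barrier for Hecke Fields of Squarefree Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
Let $k\geq2$ be an even integer and let $f\in S_k(\Gamma_0(N))$ be a newform. The Hecke field of $f$ is the number field $K_f$ generated by its Fourier coefficients $a_m(f)$. We write $d_k(N)$ for the largest degree $[K_f:\Q]$ among the newforms of weight $k$, trivial character and level exactly $N$. Equivalently, $d_k(N)$ is the size of the largest Galois orbit of such newforms. Tsaknias's extension of Maeda's conjecture \cite{Ts} leads one to expect that $d_k(N)=N^{1-o(1)}$ for squarefree $N$; see \cite[Conjecture~1]{BPR}.

The known lower bounds come from two sources. The first is equidistribution of Hecke eigenvalues. In \cite{Se97}, Serre shows that $d_k(N)\to\infty$ as $N$ grows through the integers prime to a fixed prime. Royer \cite{Ro} and Murty and Sinha \cite{MS} make this quantitative, with the bound $\sqrt{\log\log N}$, and Bettin, Perret-Gentil and Radziwi\l\l\ \cite{BPR} raise it to $\log\log N$. The second source is congruences. Lipnowski and Schaeffer \cite{LS} use them to obtain $\log\log N$ in weight $2$ for primes $N\equiv7\bmod8$. Dieulefait, Jim\'enez-Urroz and Ribet \cite{DJR} use them to find large Hecke fields at squarefree levels with any given number of prime factors. Billerey and Menares \cite[Theorem~2]{BM}, extending an argument of Mazur with Eisenstein series, prove that
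\[d_k(N)\gg_k\log N\]
for a set of primes $N$ of lower density at least $3/4$; see also \cite{KKMS}.

To our knowledge, no faster growth than $\log N$ has been proved along any sequence of squarefree levels. Both sources stop there. The Eisenstein argument bounds the degree below by the logarithm of a congruence prime, which is at most a power of $N$. The authors of \cite{BPR} explain that their method would give only $\log N$ even with the best conceivable analytic input. We show that $d_k(N)$ exceeds every power of $\log N$, and that it does so at many squarefree levels.

\begin{thm}\label{main}Let $k\geq2$ be even. There are a prime $p$ and constants $c,C>0$, depending only on $k$, with the following properties.
\begin{enumerate}[font=\upshape]
\item Let $X$ be sufficiently large in terms of $k$, and let $n$ be an integer with $1\leq n\leq c\sqrt{\log X}$. For at least
\[Xe^{-Cn^2}(\log X)^{-2n}\]
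squarefree $N\leq X$, there are a newform $f\in S_k(\Gamma_0(N))$ and a prime $\lambda\mid p$ of $K_f$ such that $K_{f,\lambda}$ is the unramified extension of $\Q_p$ of degree $2^n$.
\item For each $\alpha>0$ there is $c_\alpha>0$ such that, for all large $X$, at least $X^{1-\alpha}$ squarefree $N\leq X$ satisfy
\[d_k(N)\geq\exp\bigl(c_\alpha\sqrt{\log X}\bigr).\]
\item For each $A>0$ there is $C_A>0$ such that, for all large $X$, at least $X\exp(-C_A(\log\log X)^2)$ squarefree $N\leq X$ satisfy $d_k(N)\geq(\log X)^A$.
\end{enumerate}
When $k=2$ one can take $p=13$.
\end{thm}

The theorem is unconditional. It does not reach the conjectured bound $N^{1-o(1)}$, and it says nothing about prime levels.

We construct the Galois representation of $f$ by Ramakrishna's lifting method \cite{Ra}, in the form given by Taylor \cite{Ta}. The closest earlier result is that of Khare and Ramakrishna \cite{KR}, who use this method to show that Hecke fields of weight $2$ and squarefree level can have arbitrarily large ramification index at $p$. Their result is qualitative, whereas our problem is to keep the level small.

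Our auxiliary primes are the trivial primes of Hamblen and Ramakrishna \cite{HR}, which are also used in \cite{FKP}. At such a prime the Steinberg condition is already nonlinear modulo $p^2$. We choose $2n$ of them so that these conditions contain the equations $z_j^2=z_{j-1}$, and so each pair of primes doubles the degree. Taking primes in pairs, to get around a Frobenius element that cannot be prescribed, is an idea of Khare, Larsen and Ramakrishna \cite{KLR}. Finally, a large sieve shows that all $2n$ primes can be taken of size $e^{O(n)}$, which gives $\log N=O(n^2)$.

\subsection{Hecke fields and simple factors of $J_0(N)$}
A newform $f$ of weight $2$ determines a quotient $A_f$ of $J_0(N)$ of dimension $[K_f:\Q]$. If $N$ is squarefree, then $A_f$ is absolutely simple by a theorem of Ribet \cite{Ri75}. Theorem~\ref{main} therefore gives $X^{1-\alpha}$ squarefree levels $N\leq X$ at which the new part of $J_0(N)$ has an absolutely simple factor of dimension at least $\exp(c_\alpha\sqrt{\log N})$.

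The restrictions on the level and the character matter. If $N$ is divisible by a high power of a prime, or if $f$ has a character of large order, then $K_f$ contains a large abelian field; see \cite{Br} and \cite[Section~1]{BPR}. In odd weight, the coefficients at the bad primes can force many square roots into a small cyclotomic extension of $K_f$ \cite[Theorem~3]{BPR}. None of this happens in our setting. Nor do we use a residual representation with a large field of definition. All of our forms have the same residual representation, defined over $\F_p$, and the large residue field first appears in the traces modulo $p^2$.

\subsection{Reduction to linear algebra}\label{setup}
We write $\epsilon$ for the $p$-adic cyclotomic character and $\omega$ for its reduction. Frobenius elements are arithmetic. For a finite set of primes $\Sigma$, we write $G_\Sigma$ for the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$.

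Fix a newform $f_0$ of weight $k$, trivial character and squarefree level $N_0$. One exists at every large prime level. If $p$ splits completely in $K_{f_0}$, then a choice of prime above $p$ gives a representation $\rho_0:G_\Q\to\GL_2(\Z_p)$ of determinant $\epsilon^{k-1}$.

\begin{lem}\label{choice}There is a prime $p\equiv1\bmod4$, with $p>k+1$ and $p\nmid N_0$, which splits completely in $K_{f_0}$ and satisfies the following conditions.
\begin{enumerate}[label=(\alph*),font=\upshape]
\item The image of $\rhob_0$ contains $\SL_2(\F_p)$.
\item Among newforms of weight $k$ with coefficients in $\overline{\Q}_p$, any character and level dividing $N_0$, only $f_0$ has residual representation $\rhob_0$.
\item The representation $\rhob_0$ is ramified at every prime dividing $N_0$.
\end{enumerate}\end{lem}
\begin{proof}Infinitely many primes split completely in $K_{f_0}(i)$. The form $f_0$ has no complex multiplication, so (a) holds for all large $p$ by \cite[Theorem~2.1]{Ri85} and \cite[Proposition~15]{Se72}. There are finitely many newforms $g\neq f_0$ to consider in (b). For each of them choose a prime $\ell\nmid N_0$ with $a_\ell(g)\neq a_\ell(f_0)$, and take $p$ prime to $\ell$ and to the norm of the difference. If $\rhob_0$ were unramified at a prime $\ell\mid N_0$, then by level lowering \cite[Theorem~1.1]{Di} it would arise in weight $k$ and level $N_0/\ell$. So (b) implies (c).\end{proof}

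For $k=2$ we may take $N_0=11$ and $p=13$: here (a) is in \cite[Section~5.5]{Se72}, and (b) holds because $X_1(11)$ has genus $1$. We now fix $p$. All constants below may depend on $\rho_0$.

Put $r_0=\rho_0\otimes\epsilon^{1-k/2}$, so that $\det r_0=\epsilon$, and let $\rb$ be its reduction. The image of $r_0$ contains $\SL_2(\Z_p)$, by (a) and \cite[Chapter~IV, Section~3.4, Lemma~3]{Se68}. It is therefore all of $\GL_2(\Z_p)$. Let $V$ be the space of trace zero $2\times2$ matrices over $\F_p$, with $G_\Q$ acting through $\Ad\rb$. This module is absolutely irreducible, and the form $\tr(UU')$ identifies its Cartier dual with $V(1)$.

Let $S$ be the set of primes dividing $N_0p$. For $v\in S$, a lift $r$ of $\rb|_{G_v}$ of determinant $\epsilon$ is called \emph{minimal} in the following cases. If $v=p$, we ask that $r\otimes\epsilon^{k/2-1}$ be Fontaine--Laffaille with the same weights $\{0,k-1\}$ as $\rho_0$. If $v\mid N_0$, we ask that inertia act through a conjugate of the upper triangular unipotent group. The representation $r_0$ is minimal at every $v\in S$.

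Minimal lifts are parametrized by a power series ring over $\Z_p$ \cite[Sections~2.4.1 and~2.4.4]{CHT}. Its tangent space is the full preimage in $Z^1(G_v,V)$ of a subspace $\cL_v\subseteq H^1(G_v,V)$, where
\[\dim\cL_p=\dim H^0(G_p,V)+1,\qquad\dim\cL_v=\dim H^0(G_v,V)\quad(v\mid N_0).\]
We will use the following modularity results. For $k=2$ they are due to Wiles and Taylor--Wiles \cite{Wi,TW}.

\begin{thm}[{Diamond--Flach--Guo \cite[Section~3]{DFG}}]\label{dfg}Let $\rhob_0$ be as above, and let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$.
\begin{enumerate}[label=(\alph*),font=\upshape]
\item The universal ring over $\cO$ for deformations of $\rb$ that have determinant $\epsilon$, are unramified outside $S$ and are minimal at $S$ is isomorphic to the $\cO$-subalgebra of $\prod_g\cO$ generated by the tuples $(a_\ell(g))_g$ for $\ell\notin S$. Here $g$ runs over the newforms in $S_k(\Gamma_0(N_0))$ with residual representation $\rhob_0$.
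\item Every lift of $\rhob_0$ to the ring of integers of a finite extension of $\Q_p$ that is ramified at finitely many primes, and is crystalline at $p$ with the Hodge--Tate weights of $\rho_0$, arises from a newform of weight $k$.
\end{enumerate}\end{thm}

Let $Q$ be a finite set of primes disjoint from $S$. We write $\Sel^Q$ for the space of classes in $H^1(G_{S\cup Q},V)$ that lie in $\cL_v$ for all $v\in S$, with no condition at $Q$. We define $\Sel^Q_*\subseteq H^1(G_{S\cup Q},V(1))$ in the same way from the annihilators $\cL_v^\perp$. If conditions $\cL_q$ are also imposed for $q\in Q$, then Wiles's formula \cite[Proposition~1.6]{Wi} reads
\begin{equation}\label{wiles}\dim(\text{Selmer group})-\dim(\text{dual Selmer group})=\sum_{q\in Q}\bigl(\dim\cL_q-\dim H^0(G_q,V)\bigr),\end{equation}
since the contributions of $p$ and $\infty$ cancel. By Lemma~\ref{choice}(b), the ring in Theorem~\ref{dfg}(a) is $\cO$, so its tangent space vanishes. Together with \eqref{wiles} this gives
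\begin{equation}\label{vanish}\Sel^\emptyset=\Sel^\emptyset_*=0.\end{equation}

Let $\cP$ be the set of primes $q\notin S$ for which we can choose a decomposition group $G_q\subset G_\Q$ and a Frobenius lift $\sigma_q\in G_q$ with
\begin{equation}\label{type}r_0(\sigma_q)\equiv\diag(1+2p,\,1-p)\bmod p^2.\end{equation}
By Chebotarev's theorem $\cP$ has positive density. We fix these choices once and for all. If $q\in\cP$, then $\rb$ is trivial on $G_q$ and $q\equiv1+p\bmod p^2$.

Fix a primitive $p$th root of unity $\zeta$, and use it to identify $V(1)$ with $V$ as a vector space. For $q\in\cP$, fix an element $\tau_q$ of the inertia subgroup of $G_q$ with $\tau_q(q^{1/p})=\zeta q^{1/p}$. The maximal pro-$p$ quotient of $G_q$ is generated by $\sigma_q$ and $\tau_q$, subject to the single relation $\sigma_q\tau_q\sigma_q^{-1}=\tau_q^q$. Hence evaluation at $\sigma_q$ and $\tau_q$ identifies $H^1(G_q,V)=\Hom(G_q,V)$ with $V\times V$, and the same holds for $V(1)$.

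\begin{prop}\label{linear}For $q\in\cP$ and $U\in V$, there are unique classes $\phi_{q,U}\in\Sel^{\{q\}}$ and $\psi_{q,U}\in\Sel_*^{\{q\}}$ that take the value $U$ at $\tau_q$. For $q,q'\in\cP$, define $M(q,q')\in\End(V)$ by
\[M(q,q')U=\phi_{q',U}(\sigma_q).\]
Then for every finite $Q\subset\cP$, the map $\phi\mapsto(\phi(\tau_q))_{q\in Q}$ is an isomorphism $\Sel^Q\to V^Q$, and
\begin{equation}\label{link}\phi(\sigma_q)=\sum_{q'\in Q}M(q,q')\phi(\tau_{q'})\qquad(\phi\in\Sel^Q,\ q\in Q).\end{equation}\end{prop}
\begin{proof}A class that vanishes at $\tau_q$ is unramified at $q$. So by \eqref{vanish}, evaluation at the $\tau_q$ is injective on $\Sel^Q$ and on $\Sel_*^Q$. Apply \eqref{wiles} with $Q=\{q\}$, first with $\cL_q=H^1(G_q,V)$ and then with $\cL_q=0$. We find that $\Sel^{\{q\}}$ and $\Sel_*^{\{q\}}$ have dimension at least $3$, which proves the first statement. It follows that $\Sel^Q\to V^Q$ is onto, and that each $\phi\in\Sel^Q$ equals $\sum_{q'\in Q}\phi_{q',\phi(\tau_{q'})}$. Evaluating at $\sigma_q$ gives \eqref{link}.\end{proof}

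We call the $M(q,q')$ \emph{linking maps}. In section~\ref{sec2} we show that they can be prescribed freely for $q\neq q'$, using small primes. We have no such control over $M(q,q)$. In section~\ref{sec3} we give a pattern of linking maps that works whatever $M(q,q)$ may be, and in section~\ref{sec4} we pass from this pattern to a newform.

\section{Primes with prescribed linking maps}\label{sec2}
We write $\cP(Y)=\cP\cap(Y,2Y]$.

\begin{thm}\label{primes}There are constants $c_1,C_1>0$ such that, for every large $Y$, some $\Theta\in\End(V)$ has the following property. Let $1\leq s\leq c_1\log Y$, and let $M_{ij}\in\End(V)$ be given for all $1\leq i,j\leq s$ with $i\neq j$. Then there are at least $e^{-C_1s^2}(Y/\log Y)^s$ tuples $(q_1,\ldots,q_s)$ of distinct primes in $\cP(Y)$ with
\[M(q_i,q_i)=\Theta\quad\text{for all }i,\qquad M(q_i,q_j)=M_{ij}\quad\text{for all }i\neq j.\]\end{thm}
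\begin{proof}
The main input is a bilinear estimate. Estimates of this kind for residue symbols appear in \cite{FIMR}, and for symbols governing Galois cohomology classes in \cite{Sm}. We prove the version that we need directly.

Let $F$ be the fixed field of $\ker\rb$, and put $d=[F:\Q]$. The field $F$ contains $\zeta$. Each $q\in\cP$ splits completely in $F$, and our choice of $G_q$ singles out a prime $\fq$ of $F$ above $q$, of norm $q$. We write $e_p(x)=\exp(2\pi ix/p)$.

\begin{lem}\label{chars}Let $\Lambda_1$ and $\Lambda_2$ be linear forms on $\End(V)$, not both zero. For each $q\in\cP$ there is a Hecke character $\chi_q$ of $F$, of order $p$, which is unramified outside the primes above $S\cup\{q\}$, is ramified at some prime above $q$, and satisfies
\[\chi_q(\fq')=e_p\bigl(\Lambda_1(M(q',q))+\Lambda_2(M(q,q'))\bigr)\qquad\text{for all }q'\in\cP\setminus\{q\}.\]\end{lem}
\begin{proof}The group $G_F$ acts trivially on $V$ and on $V(1)$. So we may define homomorphisms $\Phi_q,\Psi_q:G_F\to\End(V)$ by
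\[\Phi_q(\gamma)U=\phi_{q,U}(\gamma),\qquad\Psi_q(\gamma)U=\psi_{q,U}(\gamma).\]
They are unramified outside $S\cup\{q\}$, and $M(q',q)=\Phi_q(\sigma_{q'})$ by definition.

To express $M(q,q')$ in the same way, we use reciprocity. For $\ell\in\cP$, the local Tate pairing is
\[\inv_\ell(\phi\cup\psi)=\pm\tfrac1p\bigl(\tr(\phi(\sigma_\ell)\psi(\tau_\ell))-\tr(\phi(\tau_\ell)\psi(\sigma_\ell))\bigr),\]
with a sign that does not depend on $\ell$. Indeed, the cup product on the plane $H^1(G_\ell,\F_p)$ is alternating, so it is determined by the pairing of an unramified character with the Kummer class of $\ell$. By our normalization of $\tau_\ell$, that Kummer class takes the value $1$ at $\tau_\ell$.

Now take $\phi=\phi_{q',U}$ and $\psi=\psi_{q,U'}$. The local invariants of $\phi\cup\psi$ sum to zero. They vanish at $v\in S$ because $\cL_v$ annihilates $\cL_v^\perp$, at $\infty$ because $p$ is odd, and at every other $v\neq q,q'$ because both classes are unramified. Since $\phi(\tau_q)=\psi(\tau_{q'})=0$, we obtain
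\[\tr\bigl((M(q,q')U)\,U'\bigr)=\tr\bigl(U\,(\Psi_q(\sigma_{q'})U')\bigr).\]
That is, $M(q,q')=\Psi_q(\sigma_{q'})^\dagger$, where $\dagger$ is the adjoint for the trace form.

Define $\theta_q:G_F\to\F_p$ by $\theta_q(\gamma)=\Lambda_1(\Phi_q(\gamma))+\Lambda_2(\Psi_q(\gamma)^\dagger)$. Let $\chi_q$ be the Hecke character that corresponds to $e_p\circ\theta_q$ by class field theory. It remains to show that $\chi_q$ is ramified above $q$. For $\gamma\in G_\Q$, the element $\gamma\tau_q\gamma^{-1}$ lies in an inertia group of $G_F$ above $q$, and the cocycle relation gives
\[\theta_q(\gamma\tau_q\gamma^{-1})=\Lambda_1(\Ad g)+\det(g)\,\Lambda_2(\Ad g^{-1}),\qquad g=\rb(\gamma).\]
Suppose that this vanishes for all $g\in\GL_2(\F_p)$. Replacing $g$ by $2g$ fixes the first term and multiplies the second by $4\neq1$, so each term vanishes identically. Since $V$ is absolutely irreducible, the maps $\Ad g$ span $\End(V)$. Hence $\Lambda_1=\Lambda_2=0$, a contradiction.\end{proof}

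\begin{lem}\label{sieve}Put $m=2d+2$ and $\delta=1/(4m)$. Let $Y\geq2$ and $\cA\subseteq\cP(Y)$. All but $O(Y^{1/2})$ of the primes $q\in\cP(Y)$ satisfy
\[\Bigl|\#\{q'\in\cA\setminus\{q\}:M(q',q)=M_1,\ M(q,q')=M_2\}-p^{-18}\#\cA\Bigr|\leq Y^{1-\delta}\]
for all $M_1,M_2\in\End(V)$. The implied constant does not depend on $\cA$.\end{lem}
\begin{proof}There is a fixed ideal $\fc$ of $F$, supported above $S$, such that the conductor of every character $\chi_q$ in Lemma~\ref{chars} divides $\fc q$. This is because a character of order $p$ is tame away from $p$, and has bounded conductor at each prime above $p$. We regard $\chi_q$ as a character modulo $\fc q$, so it vanishes on ideals not prime to $\fc q$. The group $\End(V)^2$ has order $p^{18}$. By orthogonality of its characters, it suffices to fix $(\Lambda_1,\Lambda_2)\neq(0,0)$ and to show that
\[S_q=\sum_{q'\in\cA}\chi_q(\fq')\]
satisfies $|S_q|\leq Y^{1-\delta}$ for all but $O(Y^{1/2})$ primes $q\in\cP(Y)$.

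We first prove a large sieve inequality by duality, as in \cite{DK}. Put $Z=(2Y)^m$. For $q\neq q'$ in $\cP(Y)$, the character $\chi_q\overline{\chi}_{q'}$ is ramified above $q$, so its $L$-function is entire. Its modulus $\fc qq'$ has norm $O(Y^{2d})$ and has $O(1)$ prime factors. The convexity bound \cite[Chapter~5]{IK} therefore gives
\[L(\tfrac12+it,\chi_q\overline{\chi}_{q'})\ll Y^d(1+|t|)^{d/2}.\]
By Mellin inversion and a shift of the contour,
\[\sum_\fa\chi_q\overline{\chi}_{q'}(\fa)e^{-\Nm\fa/Z}=\frac1{2\pi i}\int_{(1/2)}L(u,\chi_q\overline{\chi}_{q'})\Gamma(u)Z^u\,du\ll Y^dZ^{1/2}.\]
For $q=q'$ the sum on the left is $O(Z)$. Since $\#\cP(Y)\leq Y$ and $Y^{d+1}\leq Z^{1/2}$, any complex numbers $\beta_q$ satisfy
\[\sum_{\Nm\fa\leq Z}\Bigl|\sum_{q\in\cP(Y)}\beta_q\chi_q(\fa)\Bigr|^2\ll\sum_\fa e^{-\Nm\fa/Z}\Bigl|\sum_{q\in\cP(Y)}\beta_q\chi_q(\fa)\Bigr|^2\ll Z\sum_{q\in\cP(Y)}|\beta_q|^2.\]
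A matrix and its transpose have the same operator norm. So for any complex numbers $x_\fa$,
\begin{equation}\label{ls}\sum_{q\in\cP(Y)}\Bigl|\sum_{\Nm\fa\leq Z}x_\fa\chi_q(\fa)\Bigr|^2\ll Z\sum_{\Nm\fa\leq Z}|x_\fa|^2.\end{equation}

Now expand $S_q^m=\sum_\fa x_\fa\chi_q(\fa)$, where $x_\fa$ is the number of $m$-tuples in $\cA$ with $\fq'_1\cdots\fq'_m=\fa$. These coefficients do not depend on $q$ and are supported on $\Nm\fa\leq Z$. They satisfy $0\leq x_\fa\leq m!$ and $\sum x_\fa\leq Y^m$. Hence \eqref{ls} gives $\sum_q|S_q|^{2m}\ll Y^{2m}$. The number of $q$ with $|S_q|>Y^{1-\delta}$ is therefore $O(Y^{2m\delta})=O(Y^{1/2})$.\end{proof}

We return to Theorem~\ref{primes}. By Chebotarev's theorem and the pigeonhole principle, there is a constant $a>0$ such that, for every large $Y$, some $\Theta$ makes the set
\[\cA_0=\{q\in\cP(Y):M(q,q)=\Theta\}\]
have at least $aY/\log Y$ elements. Put $\eta=1/(2p^{18})$, and choose $c_1$ so that $\eta^s\geq Y^{-\delta/2}$ whenever $s\leq c_1\log Y$.

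We choose the primes one at a time. Suppose that $q_1,\ldots,q_{i-1}$ have been chosen. For $j\geq i$, put
\[\cA_{i,j}=\{q\in\cA_0\setminus\{q_1,\ldots,q_{i-1}\}:M(q,q_h)=M_{jh}\text{ and }M(q_h,q)=M_{hj}\text{ for all }h<i\}.\]
Our inductive hypothesis is that $\#\cA_{i,j}\geq\eta^{i-1}aY/\log Y$ for all $j\geq i$, which holds when $i=1$. In particular, these sets have at least $aY^{1-\delta/2}/\log Y$ elements.

Apply Lemma~\ref{sieve} to each $\cA_{i,j}$ with $j>i$. There are $O(sY^{1/2})$ exceptional primes in all, so for large $Y$ at least half of the elements of $\cA_{i,i}$ are not exceptional. Let $q_i$ be any of these. For $j>i$ and large $Y$ we then have
\[\#\cA_{i+1,j}\geq p^{-18}\#\cA_{i,j}-Y^{1-\delta}\geq\eta\,\#\cA_{i,j},\]
so the induction continues. Every tuple obtained in this way has the required linking maps. The number of such tuples is at least
\[\prod_{i=1}^s\frac{\eta^{i-1}aY}{2\log Y}\geq e^{-C_1s^2}\Bigl(\frac Y{\log Y}\Bigr)^s\]
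for a suitable constant $C_1$.
\end{proof}

\section{Lifting modulo $p^2$}\label{sec3}
Fix a nonsquare $\nu\in\F_p^\times$ and an integer $n\geq1$. Choose elements of $\overline{\F}_p$ with
\[z_0=\nu,\qquad z_j^2=z_{j-1}\quad(1\leq j\leq n).\]
Since $p\equiv1\bmod4$, the element $-4$ is a square in $\F_p$, so $\nu\notin-4\F_p^{4}$. By Capelli's criterion, $x^{2^n}-\nu$ is irreducible over $\F_p$. Thus $\F=\F_p(z_n)$ has degree $2^n$ over $\F_p$. It contains every $z_j$, and no $z_j$ is $0$ or $1$. Let $W$ be the ring of Witt vectors of $\F$, and put $V_\F=V\otimes\F$. We extend all linking maps and Selmer groups $\F$-linearly, and for $v\in S$ we continue to write $\cL_v$ for $\cL_v\otimes\F$.

We will use the matrices
\[H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad E=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad B(z)=\begin{pmatrix}-z&1\\-z^2&z\end{pmatrix},\quad B'(z)=\begin{pmatrix}-1&0\\-2z&1\end{pmatrix}.\]

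\subsection{Steinberg lifts at $q\in\cP$}
Let $q\in\cP$, and write $q=1+pt$, so that $t\equiv1\bmod p$. For $w=(b,y,z)\in W^3$, put $g=1+zE$ and define
\begin{equation}\label{st}\begin{aligned}
\varrho_{q,w}(\sigma_q)&=g\begin{pmatrix}q&py\\0&1\end{pmatrix}g^{-1}=1+p\bigl(\diag(t,0)+yB(z)+tzE\bigr),\\
\varrho_{q,w}(\tau_q)&=g\begin{pmatrix}1&pb\\0&1\end{pmatrix}g^{-1}=1+pbB(z).
\end{aligned}\end{equation}
These matrices lie in the pro-$p$ group $1+pM_2(W)$ and satisfy the relation between $\sigma_q$ and $\tau_q$. They therefore define a lift $\varrho_{q,w}:G_q\to\GL_2(W)$ of $\rb|_{G_q}$, with determinant $\epsilon$ and with inertia acting unipotently.

Fix a point $\overline{w}=(\overline{b},0,\overline{z})\in\F^3$ with $\overline{b}\neq0$. For $w'=(b',y',z')\in\F^3$, define $\xi_{w'}\in\Hom(G_q,V_\F)$ by
\begin{equation}\label{tangent}\xi_{w'}(\sigma_q)=y'B(\overline{z})+z'E,\qquad\xi_{w'}(\tau_q)=b'B(\overline{z})+\overline{b}z'B'(\overline{z}).\end{equation}
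Let $\cL_q(\overline{w})\subseteq H^1(G_q,V_\F)$ be the space of all the $\xi_{w'}$. The matrices $B(\overline{z})$ and $E$ are linearly independent, so $w'\mapsto\xi_{w'}$ is injective and $\dim_\F\cL_q(\overline{w})=3$.

\begin{lem}\label{local}Let $w\in W^3$ be a lift of $\overline{w}$.
\begin{enumerate}[label=(\alph*),font=\upshape]
\item If $\phi\in\Hom(G_q,V_\F)$ satisfies $\phi(\sigma_q)=\overline{z}E-H$ and $\phi(\tau_q)=\overline{b}B(\overline{z})$, then $(1+p\phi)r_0\equiv\varrho_{q,w}\bmod p^2$ on $G_q$.
\item If $m\geq2$ and $w'\in W^3$, then $\varrho_{q,w+p^{m-1}w'}\equiv(1+p^m\xi_{w'})\varrho_{q,w}\bmod p^{m+1}$, where $\xi_{w'}$ is formed from the reduction of $w'$.
\end{enumerate}\end{lem}
\begin{proof}In each part both sides are homomorphisms to a $p$-group, so it is enough to compare them at $\sigma_q$ and $\tau_q$. Part (a) follows from \eqref{type}, \eqref{st} and the identity $\diag(2,-1)-H=\diag(1,0)$. For (b), expand the right sides of \eqref{st} as polynomials in $w$. Since $y\equiv0$ and $t\equiv1\bmod p$, the terms linear in $w'$ are $p^m$ times the expressions \eqref{tangent}, modulo $p^{m+1}$. The higher terms are divisible by $p^{2m-1}$, and $2m-1\geq m+1$.\end{proof}

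\subsection{The equations $z_j^2=z_{j-1}$}
Define $T,D\in\End(V)$ on a matrix $U=(u_{ij})$ by
\[T(U)=-u_{12}H+(u_{21}-u_{11})E,\qquad D(U)=-u_{11}E.\]
Put $T_1(U)=T(U)+\nu u_{12}E$, and $T_j=T$ for $j\geq2$. We say that a set $Q$ of $2n$ distinct primes $q_1^\pm,\ldots,q_n^\pm$ in $\cP$ is a \emph{chain} of length $n$ if, for some $\Theta\in\End(V)$,
\begin{equation}\label{chain}\begin{aligned}
M(q_j^+,q_j^+)&=\Theta,&M(q_j^+,q_j^-)&=\Theta-T_j,&M(q_j^+,q_{j-1}^+)&=D\quad(j\geq2),\\
M(q_j^-,q_j^-)&=\Theta,&M(q_j^-,q_j^+)&=\Theta+T_j,&M(q_j^-,q_{j-1}^+)&=D\quad(j\geq2),
\end{aligned}\end{equation}
and $M(q,q')=0$ for all other pairs in $Q$. To the prime $q=q_j^\pm$ we attach the point $\overline{w}_q=(\pm1,0,z_j)$ and the space $\cL_q=\cL_q(\overline{w}_q)$.

\begin{thm}\label{modp2}Let $Q$ be a chain of length $n$.
\begin{enumerate}[font=\upshape]
\item There is a class $\phi\in\Sel^Q\otimes\F$ such that $\phi(\sigma_{q_j^\pm})=z_jE-H$ and $\phi(\tau_{q_j^\pm})=\pm B(z_j)$ for all $j$.
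\item If a class in $\Sel^Q\otimes\F$ lies in $\cL_q$ for every $q\in Q$, then it is zero.
\end{enumerate}\end{thm}
\begin{proof}
For a class $\phi\in\Sel^Q\otimes\F$, write $A_j^\pm=\phi(\sigma_{q_j^\pm})$ and $U_j^\pm=\phi(\tau_{q_j^\pm})$, and put $U_0^+=0$. By \eqref{link} and \eqref{chain},
\begin{equation}\label{system}\begin{aligned}
A_j^+&=\Theta(U_j^++U_j^-)-T_jU_j^-+DU_{j-1}^+,\\
A_j^-&=\Theta(U_j^++U_j^-)+T_jU_j^++DU_{j-1}^+.
\end{aligned}\end{equation}

For part 1, Proposition~\ref{linear} gives a class with $U_j^\pm=\pm B(z_j)$ for all $j$. The terms in $\Theta$ then vanish. We have $TB(z)=-H+(z-z^2)E$ and $DB(z)=zE$. Hence
\[A_j^\pm=-H+(z_j-z_j^2+z_{j-1})E=z_jE-H.\]
Here the term $z_{j-1}E$ comes from $DU_{j-1}^+$ when $j\geq2$, and from the extra term in $T_1$ when $j=1$.

For part 2 we use the following computation.

\begin{lem}\label{trans}Let $z\in\F\setminus\{0,1\}$, let $e\in\{1,-1\}$, and let $b',y',z'\in\F$. If
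\[y'B(z)+z'E=T_j\bigl(b'B(z)+ez'B'(z)\bigr)\]
for some $j$, then $b'=y'=z'=0$.\end{lem}
\begin{proof}The upper right entries give $y'=0$. The upper left entries then give $b'=0$. The lower left entries now give $z'=e(1-2z)z'$. This says that $2zz'=0$ if $e=1$, and that $2(1-z)z'=0$ if $e=-1$. In both cases $z'=0$.\end{proof}

Suppose that $\phi$ lies in every $\cL_q$. We show that $U_j^\pm=0$ by induction on $j$, so we may assume that $U_{j-1}^+=0$. Write $B=B(z_j)$ and $B'=B'(z_j)$. By \eqref{tangent}, there are $b'_\pm,y'_\pm,z'_\pm\in\F$ with
\[A_j^\pm=y'_\pm B+z'_\pm E,\qquad U_j^\pm=b'_\pm B\pm z'_\pm B'.\]
Subtracting the two equations \eqref{system} eliminates $\Theta$ and gives $A_j^--A_j^+=T_j(U_j^++U_j^-)$, that is,
\[(y'_--y'_+)B+(z'_--z'_+)E=T_j\bigl((b'_++b'_-)B-(z'_--z'_+)B'\bigr).\]
Lemma~\ref{trans} with $e=-1$ shows that $U_j^++U_j^-=0$. The first equation of \eqref{system} now reads $A_j^+=T_jU_j^+$, and Lemma~\ref{trans} with $e=1$ shows that $U_j^+=0$. Thus $U_j^-=0$ as well, which completes the induction. By Proposition~\ref{linear}, $\phi=0$.
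\end{proof}

\section{Lifting to characteristic $0$}\label{sec4}
\subsection{The newform attached to a chain}
\begin{thm}\label{newform}Let $Q$ be a chain of length $n$, and put $N=N_0\prod_{q\in Q}q$. There are a newform $f\in S_k(\Gamma_0(N))$ and a prime $\lambda\mid p$ of $K_f$ such that $K_{f,\lambda}$ is the unramified extension of $\Q_p$ of degree $2^n$.\end{thm}
\begin{proof}
Put $\Sigma=S\cup Q$. By part 2 of Theorem~\ref{modp2}, the Selmer group of $V_\F$ for the conditions $(\cL_v)_{v\in\Sigma}$ is zero. For $q\in Q$ we have $\dim_\F\cL_q=3=\dim_\F H^0(G_q,V_\F)$, so by \eqref{wiles} the dual Selmer group is zero too. The Poitou--Tate sequence, as in \cite[Section~1]{Ta}, then shows that
\begin{align}
H^1(G_\Sigma,V_\F)&\longrightarrow\bigoplus_{v\in\Sigma}H^1(G_v,V_\F)/\cL_v\quad\text{is surjective, and}\label{onto}\\
H^2(G_\Sigma,V_\F)&\longrightarrow\bigoplus_{v\in\Sigma}H^2(G_v,V_\F)\quad\text{is injective.}\label{into}
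\end{align}

\begin{lem}\label{lift}There is a lift $r:G_\Sigma\to\GL_2(W)$ of $\rb$, with determinant $\epsilon$, which is minimal at every $v\in S$ and whose restriction to $G_q$, for each $q\in Q$, is $\varrho_{q,w_q}$ for some lift $w_q\in W^3$ of $\overline{w}_q$.\end{lem}
\begin{proof}We construct compatible lifts $r_m:G_\Sigma\to\GL_2(W/p^m)$ for $m\geq2$, together with lifts $w_{q,m}\in W^3$ of $\overline{w}_q$. Each $r_m$ will have determinant $\epsilon$, will be minimal at $S$, and will equal $\varrho_{q,w_{q,m}}\bmod p^m$ on $G_q$ for $q\in Q$.

Let $\phi$ be a cocycle representing the class in part 1 of Theorem~\ref{modp2}, and put $r_2=(1+p\phi)r_0\bmod p^2$. This is minimal at $v\in S$, because $r_0$ is minimal and the class of $\phi$ lies in $\cL_v$. By Lemma~\ref{local}(a), it has the required form at $q\in Q$ for any lift $w_{q,2}$ of $\overline{w}_q$.

Suppose that $r_m$ has been constructed. At each $v\in\Sigma$ it has a local lift $r^{(v)}$ modulo $p^{m+1}$ of determinant $\epsilon$. For $v\in S$ we take a minimal lift, which exists because minimal lifts are parametrized by a power series ring. For $q\in Q$ we take $\varrho_{q,w_{q,m}}\bmod p^{m+1}$. By \eqref{into}, the global obstruction vanishes, so $r_m$ has a lift $r':G_\Sigma\to\GL_2(W/p^{m+1})$ of determinant $\epsilon$.

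Write $r'|_{G_v}=(1+p^mh_v)r^{(v)}$ with $h_v\in Z^1(G_v,V_\F)$. By \eqref{onto}, there is $h\in Z^1(G_\Sigma,V_\F)$ such that the class of $h_v-h|_{G_v}$ lies in $\cL_v$ for every $v\in\Sigma$. Put $r_{m+1}=(1-p^mh)r'$. This lift is minimal at each $v\in S$. At $q\in Q$ there are no nonzero coboundaries, so $h_q-h|_{G_q}=\xi_{w'}$ for some $w'$, which we lift to $W^3$. By Lemma~\ref{local}(b), we may take $w_{q,m+1}=w_{q,m}+p^{m-1}w'$.

The points $w_{q,m}$ converge to a lift $w_q$ of $\overline{w}_q$, and $r=\varprojlim r_m$ has the stated properties.\end{proof}

Put $\rho=r\otimes\epsilon^{k/2-1}$. This is a lift of $\rhob_0$ with determinant $\epsilon^{k-1}$. It is unramified outside $\Sigma$, and it is crystalline at $p$ with the Hodge--Tate weights of $\rho_0$. By Theorem~\ref{dfg}(b), it arises from a newform $f$ of weight $k$ and an embedding $\iota:K_f\to\overline{\Q}_p$. The determinant shows that $f$ has trivial character.

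At each prime dividing $N$, inertia acts unipotently and nontrivially. For the primes dividing $N_0$ this follows from minimality and Lemma~\ref{choice}(c). For $q\in Q$ it follows from \eqref{st}, since the first coordinate of $w_q$ is a unit. By local-global compatibility \cite{Ca,Sa}, the level of $f$ is exactly $N$.

Let $\lambda$ be the prime of $K_f$ determined by $\iota$, and identify $K_{f,\lambda}$ with the closure of $\iota(K_f)$. By strong multiplicity one, $K_f$ is generated by the $a_\ell(f)$ with $\ell\notin\Sigma$, and $\iota(a_\ell(f))=\tr\rho(\Frob_\ell)$ lies in $W$. So $K_{f,\lambda}=W'[1/p]$, where $W'$ is the ring of Witt vectors of a subfield $\F'\subseteq\F$. By Chebotarev's theorem, $W'$ contains $\tr\rho(\gamma)$ for every $\gamma\in G_\Q$. Since $\epsilon$ takes values in $\Z_p^\times$, it also contains every $\tr r(\gamma)$.

Take $q=q_n^+$ and write $w_q=(b,y,z)$. By \eqref{st}, for every $\gamma\in G_\Q$ the element
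\[\frac{\tr r(\tau_q\gamma)-\tr r(\gamma)}p=b\tr\bigl(B(z)r(\gamma)\bigr)\]
lies in $W'$. Reducing modulo $p$, we find that $\tr(B(z_n)\rb(\gamma))\in\F'$. The matrices $\rb(\gamma)$ span $M_2(\F_p)$, so every entry of $B(z_n)$ lies in $\F'$. In particular $z_n\in\F'$, and therefore $\F'=\F$.
\end{proof}

\subsection{Counting the levels}
\begin{proof}[Proof of Theorem~\ref{main}]
Choose $c>0$ with $8c^2\leq c_1$. Let $X$ be large and let $1\leq n\leq c\sqrt{\log X}$. Put
\[s=2n,\qquad Y=\tfrac12(X/N_0)^{1/s}.\]
For large $X$ we have $\log Y\geq(\log X)/(2s)\geq\sqrt{\log X}/(4c)$. Thus $Y$ is large, uniformly in $n$, and $s\leq c_1\log Y$.

Let $\Theta$ be the map given by Theorem~\ref{primes} for this $Y$. It does not depend on the $M_{ij}$, so we may take the $M_{ij}$ to be the linking maps of a chain \eqref{chain} with this $\Theta$. We obtain at least $e^{-C_1s^2}(Y/\log Y)^s$ ordered chains of length $n$ in $\cP(Y)$. Each gives a squarefree level $N\leq N_0(2Y)^s=X$ to which Theorem~\ref{newform} applies, and each level arises from at most $s!$ ordered chains. The number of levels is therefore at least
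\[\frac{X}{N_0\,2^s\,s!}\,e^{-C_1s^2}(\log X)^{-s}\geq Xe^{-Cn^2}(\log X)^{-2n}\]
for a suitable $C$. This proves part 1. At all of these levels, $d_k(N)\geq[K_{f,\lambda}:\Q_p]=2^n$.

For part 2, take $n=\lfloor c'\sqrt{\log X}\rfloor$ with $c'=\min(c,\sqrt{\alpha/(2C)})$. Then $e^{-Cn^2}\geq X^{-\alpha/2}$ and $(\log X)^{2n}=X^{o(1)}$, so we may take $c_\alpha=(c'\log2)/2$. For part 3, take $n=\lceil A\log\log X/\log2\rceil$.
\end{proof}

\section{The square root in the exponent}
The exponent $\sqrt{\log N}$ arises because we use $s=2n$ primes of size $Y$, and Theorem~\ref{primes} requires $\log Y\gg s$. That requirement cannot be weakened by a better analytic estimate.

\begin{lem}If $s>1+\log Y/(9\log p)$ and $Y\geq2$, then some collection $(M_{ij})_{i\neq j}$ is not the collection of linking maps of any $s$-tuple of distinct primes in $\cP(Y)$.\end{lem}
\begin{proof}There are $p^{9s(s-1)}$ collections and at most $Y^s$ tuples, and $p^{9(s-1)}>Y$.\end{proof}

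This does not exclude the existence of chains made of smaller primes. It shows only that they cannot be found by a theorem that treats all patterns of linking maps alike.

\end{document}
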